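\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Qq}_p}
\newcommand{\Zbar}{\overline{\Zz}_p}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\ord}{\operatorname{ord}}
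\newcommand{\val}{\operatorname{val}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Does the absolute Galois group determine a complete local domain?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a complete Noetherian normal local domain of characteristic zero with finite residue field, and let $K$ be its fraction field. In dimension one $K$ is a $p$-adic field, and such fields are not determined by their absolute Galois groups. We show that in every higher dimension the Neukirch--Uchida theorem holds: each isomorphism between the absolute Galois groups of two such fields comes from a unique isomorphism of their algebraic closures. So the abstract profinite group $G_K$ determines $K$, the ring $R$, and the \'etale open topology. We also show that a normal quasi-excellent henselian local domain is existentially definable in its fraction field, and deduce that elementarily equivalent fraction fields of complete Noetherian local domains with finite residue fields are isomorphic.
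\end{abstract}

\maketitle

\section{Introduction}
\noindent
The \'etale open topology $\mathscr{E}_K$ of \cite{JTWY24} is defined from the field $K$ alone. Dittmann, Walsberg, and Ye computed it for a wide class of fraction fields, extending \cite{JWY}.

\begin{fact}[{\cite[Corollary 1.4]{DWY}}]\label{fact:dwy}
Let $R\subsetneq K$ be a quasi-excellent henselian local domain with fraction field $K$. Then $\mathscr{E}_K$ is the $R$-adic topology.
\end{fact}

\noindent
This extends to local rings a basic feature of henselian valuations: the field remembers the topology. For valuations much more is true. A henselian valuation can often be read off from the absolute Galois group $G_K$ \cite{Koe03}, or from the first-order theory of $K$. Since every large field is elementarily equivalent to the fraction field of a henselian local domain \cite{JTWY25}, it is natural to ask the same of local rings.

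\begin{question}\label{q}
Let $R$ be a normal quasi-excellent henselian local domain and $K=\Frac(R)$.
\begin{enumerate}
\item Can $R$ and its topology be recovered from $G_K$?
\item Can they be recovered from the first-order structure of $K$?
\end{enumerate}
\end{question}

\noindent
In dimension one the answer to (1) is negative even for complete rings, as non-isomorphic $p$-adic fields can have isomorphic absolute Galois groups \cite{JR}. Our main result is that this failure disappears in higher dimension.

\begin{theorem}\label{thm:main}
Let $R$ and $R'$ be complete Noetherian local domains with finite residue fields and with fraction fields $K$ and $K'$. Suppose that $K$ has characteristic zero and $\dim R\ge 2$. Then for every isomorphism of profinite groups $\varphi\colon G_K\to G_{K'}$ there is a unique field isomorphism $\sigma\colon\Kbar\to\overline{K'}$ such that
\[
\varphi(g)=\sigma g\sigma^{-1}\quad\text{for all } g\in G_K.
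\]
It maps $K$ onto $K'$, and the normalization of $R$ onto the normalization of $R'$.
\end{theorem}

\noindent
The fields $K$ in question are the finite extensions of $\Frac\Zz_p[[T_1,\ldots,T_r]]$ with $r\ge1$. We do not assume that $\varphi$ respects a filtration, a cyclotomic character, or a projection to the Galois group of a base field.

\begin{corollary}
For $K$ as in Theorem~\ref{thm:main} we have $\operatorname{Out}(G_K)\cong\operatorname{Aut}(K)$. In particular the outer automorphism group of the absolute Galois group of $\Frac\Zz_p[[T]]$ is $\operatorname{Aut}(\Zz_p[[T]])$.
\end{corollary}

\noindent
The analogue of Theorem~\ref{thm:main} for global fields is due to Neukirch and Uchida \cite{Neu,Uch76,Uch77}, and for infinite finitely generated fields to Pop \cite{Pop94,Pop00}. Mochizuki proved versions for $p$-adic fields equipped with the ramification filtration \cite{Moc97}, and for function fields relative to a sub-$p$-adic base \cite{Moc99}. Our fields have infinite transcendence degree over $\Qq_p$, and they are large \cite{Pop10}. We know of no earlier theorem of this kind for them. We do not treat the case where $K$ has positive characteristic, as our proof depends on $p$-adic Kummer theory.

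Question~\ref{q}(2) was raised, without the normality assumption, in \cite[Remark 4.6]{DWY}, and the regular case is in \cite{JL}. For normal rings it has a short answer in all characteristics. This yields a first-order counterpart of Theorem~\ref{thm:main}, parallel to the theorem of Dittmann and Pop on finitely generated fields \cite{DP}.

\begin{theorem}[Proposition~\ref{prop:def} and Corollary~\ref{cor:ee}]
A normal quasi-excellent henselian local domain is existentially definable in its fraction field. If two complete Noetherian local domains with finite residue fields have elementarily equivalent fraction fields, then these fields are isomorphic.
\end{theorem}

\noindent
We outline the proof of Theorem~\ref{thm:main}. The subgroups of $G_K$ which look like Galois groups of $p$-adic fields give the $p$-adic points of $R$ (Section~\ref{sec:subgroups}). This use of the Galois characterization of $p$-adically closed fields goes back to Koenigsmann \cite{Koe05}. Shimizu's theorem on Hodge--Tate weights then identifies the Galois group of the constant field as a quotient of $G_K$ (Section~\ref{sec:constants}). In Section~\ref{sec:units} we show that a Kummer class whose values at all points are units has the values of a unit of $R$. Recovering functions from their values is a familiar strategy, see \cite{Uch77,Moc15}. The difficulty here is that the resulting correspondence between values is only known to be multiplicative. In Section~\ref{sec:proof} we observe that it must be \emph{continuous}, because it carries images of functions to images of functions, and these images can be both small and open. This is where $\dim R\geq 2$ is essential. By a theorem of Hoshi, which builds on \cite{Moc97}, continuity forces the correspondence to come from a field isomorphism.

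\section{Conventions and background}
\noindent
Homomorphisms and cohomology of profinite groups are continuous. A \textbf{$p$-adic field} is a finite extension $F$ of $\Qq_p$. We write $\cO_F$ for its valuation ring and $U_F$ for its group of principal units.

\subsection{Complete local domains}\label{sec:domains}
A \textbf{$p$-adic domain} is a complete Noetherian normal local domain of characteristic zero whose residue field is finite of characteristic $p$. The integral closure of a complete Noetherian local domain in a finite extension of its fraction field is again a complete Noetherian local domain, of the same dimension. So we may assume in Theorem~\ref{thm:main} that both rings are normal.

Until the end of Section~\ref{sec:proof}, $(R,\mm)$ is a $p$-adic domain of dimension $r+1\ge2$, $K=\Frac(R)$, and $G=G_K$. For a finite extension $L/K$ let $(R_L,\mm_L)$ be the integral closure of $R$ in $L$. Everything we prove about $R$ applies to $R_L$. We take $\Qbar$ inside $\Kbar$ and let $\Zbar$ be its valuation ring. Then $k=K\cap\Qbar$ is a $p$-adic field, and we let $\Delta$ be the kernel of the surjection $G\to G_k$. By Cohen's theorem $R$ is finite over a subring
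\[
\Lambda=\cO_k[[T_1,\ldots,T_r]].
\]

The ring $R[1/p]$ is excellent and Jacobson, and its residue fields at maximal ideals are $p$-adic fields. By \cite{Tem} there is a blow-up $Y\to\Spec R[1/p]$, with $Y$ regular, which is an isomorphism over the regular locus. Fix one. A \textbf{point} is a $k$-morphism $x\colon\Spec\Qbar\to Y$. It is supported at a closed point and induces a local homomorphism $R\to\Zbar$, written $f\mapsto f(x)$. Every $\cO_k$-algebra homomorphism $R\to\Zbar$ is induced by a point.

\begin{fact}\label{fact:rigid}
The rigid analytic space $Y^{\mathrm{an}}$ attached to $Y$ is smooth and geometrically connected over $k$.
\end{fact}

\begin{proof}
Let $X$ be the rigid generic fibre of $\operatorname{Spf}R$. Its points are the closed points of $\Spec R[1/p]$, with the same completed local rings, and it is connected because $R$ is a normal domain \cite[Section 7]{dJ}. Applying this to $R_{KF}$ for all finite $F/k$, we see that $X$ is normal and geometrically connected. Hence its regular locus is geometrically connected \cite[Section 2]{Con}. The space $Y^{\mathrm{an}}$ is the blow-up of $X$ in the ideal defining $Y$. It is regular, and it contains the regular locus of $X$ as a dense open subspace.
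\end{proof}

\noindent
The next fact is well known. We include the argument.

\begin{fact}\label{fact:class}
A two-dimensional $p$-adic domain $B$ has finite divisor class group.
\end{fact}

\begin{proof}
We may suppose that $B$ is not regular. Let $Z\to\Spec B$ be a resolution \cite{Lip}. The class group is the quotient of $\Pic Z$ by the subgroup generated by the exceptional curves, whose intersection matrix is negative definite. So it suffices to show that only finitely many line bundles have degree zero on all exceptional curves. Choose an effective exceptional divisor $D$ with $\cO(-D)$ ample and $H^1(D,\cO(-nD)|_D)=0$ for all $n\ge1$. By the theorem on formal functions $\Pic Z\to\Pic D$ is injective. As $D$ is a proper curve over a finite ring, it has only finitely many line bundles of degree zero on each component.
\end{proof}

\subsection{Galois groups of $p$-adic fields}
A field $M$ of characteristic zero is \textbf{$p$-adically closed} if it has a henselian valuation $w$ with finite residue field, whose value group is a $\Zz$-group in which $w(p)$ is a positive integer multiple of the least positive element. This valuation is unique. The following theorem is due to Koenigsmann, Efrat, and Pop \cite{Koe95,Efr,Pop88}.

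\begin{fact}\label{fact:kep}
A field is $p$-adically closed if and only if its absolute Galois group is isomorphic to that of a $p$-adic field.
\end{fact}

\begin{fact}\label{fact:local}
Let $F,F'$ be $p$-adic fields and $\alpha\colon G_F\to G_{F'}$ an isomorphism.
\begin{enumerate}
\item \cite[Section 1]{Moc97} $\alpha$ preserves the inertia subgroup and the cyclotomic character.
\item \cite{Hos} If the pullback under $\alpha$ of every Hodge--Tate representation of $G_{F'}$ is Hodge--Tate, then $\alpha$ is induced by a field isomorphism $\overline F\to\overline{F'}$.
\end{enumerate}
\end{fact}

\subsection{Kummer theory}\label{sec:kummer}
For a ring $A$ let $\Kum(A)=\varprojlim_n A^\times/(A^\times)^{p^n}$. For a field $E$ of characteristic zero, $\Kum(E)=H^1(G_E,\Zz_p(1))$. Since $R^\times$ is the product of the pro-$p$ group $1+\mm$ and a finite group of order prime to $p$, we have $\Kum(R)=1+\mm$.

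If $F$ is a $p$-adic field, the valuation induces $\val\colon\Kum(F)\to\Zz_p$, with kernel $U_F$. By local class field theory $U_F$ is the annihilator, under the cup product, of the unramified classes in $H^1(G_F,\Zz_p)$.

Suppose that $\cO$ is a henselian valuation ring with fraction field $M$, divisible value group, and residue field $M_0$ of characteristic zero. Then $G_M\cong G_{M_0}$, and the natural maps identify $\Kum(M)=\Kum(\cO)=\Kum(M_0)$.

\subsection{Weights}
Let $F\subseteq\Qbar$ be a $p$-adic field and $\chi$ the $p$-adic cyclotomic character. By Tate \cite[Section 3.3]{Tat}, $H^1(G_F,\Cc_p)$ is the one-dimensional $F$-vector space spanned by $\log\chi$. The \textbf{weight} of $\eta\in\Hom(G_F,\Qq_p)$ is the element $s(\eta)\in F$ such that $\eta=s(\eta)\log\chi$ in this space. Weights are unchanged by restriction to open subgroups and are compatible with conjugation by $G_{\Qq_p}$. If $\eta$ takes values in $2p\Zz_p$, then $s(\eta)$ is the generalized Hodge--Tate weight of the character $\exp\eta$, normalized so that $\chi$ has weight one.

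\begin{fact}\label{fact:weight}
The map $s\colon\Hom(G_F,\Qq_p)\to F$ is surjective, and its kernel consists of the unramified homomorphisms.
\end{fact}

\noindent
The kernel is computed in \cite[Section 3.3]{Tat}. Surjectivity follows because $\Hom(G_F,\Qq_p)$ has dimension $[F:\Qq_p]+1$.

\begin{fact}[{Shimizu \cite[Theorem 1.1]{Shi}}]\label{fact:shimizu}
Let $X$ be a smooth geometrically connected rigid analytic variety over a $p$-adic field. The generalized Hodge--Tate weights of the stalks of a $\Qq_p$-local system on $X$ are constant on $X(\Qbar)$.
\end{fact}

\section{Values of functions}
\noindent
We need a maximum principle, an open mapping theorem, and a form of Hartogs' theorem.

\begin{lemma}\label{lem:max}
Let $f\in K\setminus R$, and let $h\in R$ be nonzero with $hf\in R$. Then there is a point $x$ with $h(x)\ne0$ and $|f(x)|>1$. In particular, a nonzero element of $R$ is nonzero at some point.
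\end{lemma}

\begin{proof}
As $f$ is not integral over $R$, the ideal $(\mm,f^{-1})$ of $R[f^{-1}]$ is proper, hence maximal. Let $A$ be the localization at this ideal, and let $\qq$ be maximal among the primes of $A$ not containing $ph$. Then $A/\qq$ is a one-dimensional Noetherian local domain. It is $p$-adically separated and finite modulo $p$, hence finite over $\Zz_p$. So it has a local $\cO_k$-embedding into $\Zbar$, and this gives the required point. For the last claim take $f=1/p$ and replace $h$ by $ph$.
\end{proof}

\begin{lemma}\label{lem:open}
If $u\in R\setminus k$, then the set of values of $u$ at points contains a nonempty open subset of $\Qbar$.
\end{lemma}

\begin{proof}
Let $P(T,Z)\in\Lambda[Z]$ be the minimal polynomial of $u$ over $\Frac\Lambda$, and let $c_0\in\Zbar$ be a root of $P(0,Z)$. The power series $P(T,c_0)$ is nonzero, since otherwise $u$ would be conjugate to $c_0$, hence algebraic over $k$. Choose $b\in\Zz_p^r$ such that $P(bS,c_0)=\sum_{j\ge1}a_jS^j$ is nonzero, say $a_j\neq0$.

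Let $c\in\Qbar$ satisfy $|c-c_0|<|a_j|$. The constant term of $P(bS,c)$ then has smaller absolute value than its $j$th coefficient. By Weierstrass preparation this series has a zero $t$ with $|t|<1$. The homomorphism $\Lambda[u]\to\Zbar$ given by $T\mapsto bt$ and $u\mapsto c$ extends to the integral extension $R$. So $c$ is a value of $u$.
\end{proof}

\noindent
Let $D\subseteq\Qbar^{\,r}$ be the open unit polydisc. A \textbf{coordinate line} over a finite extension $F/k$ is a subset of $D$ obtained by fixing all coordinates but one at values in $F$. We call the remaining coordinate $S$.

\begin{lemma}\label{lem:hartogs}
Let $\delta\in\Lambda$ be nonzero and let $\tau$ be a function from $\{t\in D:\delta(t)\neq0\}$ to $\Qbar$. Suppose that, for every finite $F/k$ and every coordinate line over $F$ on which $\delta$ is not identically zero, the restriction of $\tau$ is given by an element of $\cO_F[[S]]$. Then $\tau$ is given by an element of $\Lambda$.
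\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=1$ being the hypothesis. Write $T'=(T_2,\ldots,T_r)$ and $\Lambda'=\cO_k[[T']]$. A nonzero element of $\cO_F[[S]]$ has only finitely many zeros. So there are distinct $a_0,a_1,\ldots\in p\cO_k$ with $\delta(a_i,T')\ne0$ for all $i$. By induction $\tau(a_i,\cdot)$ is given by some $\tau_i\in\Lambda'$.

Let $c_n\in\Lambda'[1/p]$ be the $n$th divided difference of $\tau_0,\ldots,\tau_n$ at the nodes $a_0,\ldots,a_n$. If $\delta(a_i,t')\neq0$ for all $i\le n$, then $c_n(t')$ is a divided difference of an element of $\cO_F[[S]]$, where $F=k(t')$, so $|c_n(t')|\le1$. Lemma~\ref{lem:max}, applied to $\Lambda'$, gives $c_n\in\Lambda'$. Therefore the Newton series
\[
\tilde\tau=\sum_{n\ge0}c_n(T')\prod_{i<n}(T_1-a_i)
\]
converges in $\Lambda$, and $\tilde\tau(a_i,T')=\tau_i$ for all $i$.

Fix $t'$ such that $\delta(T_1,t')\ne0$. Then $\delta(a_i,t')\neq0$ for all but finitely many $i$. The power series giving $\tau(\cdot,t')$ and $\tilde\tau(\cdot,t')$ agree at these $a_i$, so they are equal.
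\end{proof}

\section{$p$-adic subgroups}\label{sec:subgroups}
\noindent
A \textbf{$p$-adic subgroup} of a profinite group is a closed subgroup which is isomorphic to the absolute Galois group of a $p$-adic field. By Fact~\ref{fact:kep}, the $p$-adic subgroups of $G$ correspond to the $p$-adically closed extensions of $K$ in $\Kbar$.

\begin{lemma}\label{lem:dominate}
Let $(A,\mathfrak n)$ be a henselian local domain with finite residue field, contained in a $p$-adically closed field $(M,w)$. Then $w\ge0$ on $A$ and $w>0$ on $\mathfrak n$. In particular $A$ has residue characteristic $p$.
\end{lemma}

\begin{proof}
The group $1+\mathfrak n$ is $\ell$-divisible for all primes $\ell$ but one. Suppose that $a\in\mathfrak n$ and $w(a)<0$. For large $n$ we have
\[
w(1+pa^n)-nw(1+a)=w(p).
\]
So $w(p)$ is divisible by almost all primes, which is false. Hence $w\geq0$ on $\mathfrak n$. If $q=|A/\mathfrak n|$ then $a^q-a\in\mathfrak n$ for all $a\in A$, so $w\ge0$ on $A$. Finally suppose that $a\in\mathfrak n$ and $w(a)=0$. As $w$ has finite residue field, $w(1-a^n)>0$ for some $n\geq 1$. This is impossible since $1-a^n\in A^\times$.
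\end{proof}

\noindent
Let $H\le G$ be a $p$-adic subgroup, with fixed field $M_H$ and $p$-adic valuation $w_H$. Let $\cO_H$ be obtained by inverting $p$ in the valuation ring of $w_H$. This is a henselian valuation ring with divisible value group, and it contains $R[1/p]$. Its residue field contains $\Qq_p$ and is discretely valued with finite residue field, so it is a $p$-adic field. By Hensel's lemma it is the isomorphic image of
\[
F_H=M_H\cap\Qbar.
\]
Thus $G\to G_k$ maps $H$ isomorphically onto $G_{F_H}$. We write the residue map $\cO_H\to F_H$ as $f\mapsto f(H)$. The value $f(H)$ is unchanged when $H$ is replaced by an open subgroup, and
\begin{equation}\label{eq:conj}
(gf)(gHg^{-1})=g(f(H))\quad\text{for } g\in G.
\end{equation}
By the valuative criterion there is a canonical morphism $\Spec\cO_H\to Y$. Its restriction to the residue field is a point $x_H$, and $f(H)=f(x_H)$ for $f\in R$.

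\begin{lemma}\label{lem:lift}
Let $A$ be a regular local ring and $M_0$ a $p$-adically closed algebraic extension of its residue field. Then some algebraic extension $M$ of $\Frac(A)$ has a henselian valuation ring dominating $A$, with residue field $M_0$ and divisible value group. The field $M$ is $p$-adically closed under the composite valuation. If $A$ is a discrete valuation ring, we can arrange that a given uniformizer has roots of all orders in $M$.
\end{lemma}

\begin{proof}
A regular system of parameters defines a valuation dominating $A$, with the same residue field, whose value group is free on the values of the parameters. Pass to the henselization, then to the unramified extension with residue field $M_0$, and adjoin a compatible system of roots of each parameter.
\end{proof}

\begin{corollary}\label{cor:points}
Every point is of the form $x_H$. For every scheme-theoretic point $y\in Y$, the residue field $\kappa(y)$ has a $p$-adically closed algebraic extension.
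\end{corollary}

\begin{proof}
Let $x$ be a point supported at $y$. Lemma~\ref{lem:lift}, with $A=\cO_{Y,y}$ and $M_0=\kappa(y)$, gives an $H$ such that $x_H$ is supported at $y$. Then $x$ and $x_H$ are conjugate under $G_k$, so we may replace $H$ by a conjugate to get $x=x_H$. For the second claim, apply Lemma~\ref{lem:lift} to the local ring of the closure of $y$ at a regular closed point.
\end{proof}

\noindent
By Lemma~\ref{lem:max} and Corollary~\ref{cor:points}, an element $f\in R$ is determined by its values $f(H)$, and
\begin{equation}\label{eq:R}
R=\{f\in K: w_H(f)\ge0\text{ for all $p$-adic subgroups }H\le G\}.
\end{equation}

\section{The constant field}\label{sec:constants}
\noindent
In this section we describe $\Delta$ in terms of the group $G$.

\begin{proposition}\label{prop:weight}
Let $\eta\in\Hom(G,\Qq_p)$. The weight of $\eta|_H$ is the same for all $p$-adic subgroups $H\le G$, and it lies in $k$.
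\end{proposition}

\begin{proof}
After scaling, $\eta$ takes values in $2p\Zz_p$. Let $y\in Y$ have codimension one. An inertia group at $y$ is isomorphic to $\widehat\Zz(1)$, and the restriction of $\eta$ to it is invariant under $G_{\kappa(y)}$. By Corollary~\ref{cor:points} the $p$-adic cyclotomic character of $\kappa(y)$ is nontrivial, so this restriction is zero. By purity of the branch locus, $\eta$ factors through $\pi_1(Y)$.

Hence $\exp\eta$ defines a local system of rank one on $Y$, and so on $Y^{\mathrm{an}}$. As $\cO_H$ is henselian and maps to $Y$, the stalk at $x_H$ is the character $\exp\eta|_H$ of $H\cong G_{F_H}$. By Facts~\ref{fact:rigid} and~\ref{fact:shimizu} its weight $s$ does not depend on $H$. Replacing $H$ by $gHg^{-1}$ replaces $s$ by $g(s)$. So $s$ is fixed by $G$.
\end{proof}

\noindent
For an open normal subgroup $N\le G$, let $V_N$ be the quotient of $\Hom(N,\Qq_p)$ by the subspace of homomorphisms which vanish on the inertia subgroup of every $p$-adic subgroup of $N$. The group $G$ acts on $V_N$ by conjugation. By Fact~\ref{fact:local}(1), this construction only uses the profinite group $G$.

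\begin{corollary}\label{cor:delta}
$\Delta$ is the set of elements of $G$ which act trivially on $V_N$ for every $N$.
\end{corollary}

\begin{proof}
Write $N=G_L$ and $k_L=L\cap\Qbar$. By Proposition~\ref{prop:weight} for $L$ and Fact~\ref{fact:weight}, the weight is a $G$-equivariant injection $V_N\to k_L$. The homomorphisms which factor through $G_{k_L}$ show that it is surjective. The fields $k_L$ exhaust $\Qbar$.
\end{proof}

\section{Units}\label{sec:units}
\noindent
For $\xi\in\Kum(K)$ and a $p$-adic subgroup $H$, let $\xi(H)$ be the restriction of $\xi$ to
\[
H^1(H,\Zz_p(1))=\Kum(M_H)=\Kum(F_H).
\]
We call $\xi$ a \textbf{unit class} if $\xi(H)\in U_{F_H}$ for every $H$. The class of any $u\in1+\mm$ is a unit class, and its value at $H$ is $u(H)$. The aim of this section is the converse.

\begin{proposition}\label{prop:units}
For every unit class $\xi$ there is a unique $u\in1+\mm$ such that $\xi(H)=u(H)$ for all $p$-adic subgroups $H\leq G$.
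\end{proposition}

\noindent
We prove this in dimension two, and then pass to higher dimension by restricting to curves.

\begin{lemma}\label{lem:unram}
If $\xi$ is a unit class and $y\in Y$, then $\xi$ lies in the subgroup $\Kum(\cO_{Y,y})$ of $\Kum(K)$.
\end{lemma}

\begin{proof}
The ring $\cO_{Y,y}$ is factorial, so $K^\times$ is the product of $\cO_{Y,y}^\times$ and a free abelian group with one generator for each height one prime. It therefore suffices to treat points $y$ of codimension one. Let $\varpi$ be a uniformizer at $y$, and write $\xi=\varpi^a\xi_0$ with $a\in\Zz_p$ and $\xi_0\in\Kum(\cO_{Y,y})$.

Fix a $p$-adically closed algebraic extension $M_0$ of $\kappa(y)$. Its valuation induces a map $\val\colon\Kum(M_0)\to\Zz_p$. Let $\bar\xi_0\in\Kum(M_0)$ be the image of $\xi_0$. Apply Lemma~\ref{lem:lift} twice, with the uniformizers $\varpi$ and $p\varpi$. This gives two $p$-adic subgroups at which the values of $\xi$ are identified with $\bar\xi_0$ and $p^{-a}\bar\xi_0$, respectively. Both values have valuation zero. So $a\val(p)=0$, and $a=0$.
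\end{proof}

\noindent
A unit class $\xi$ thus has an image $\xi(y)\in\Kum(\kappa(y))$ for every $y\in Y$. If $y$ is the support of $x_H$, then $\xi(y)$ maps to $\xi(H)$. Hence $\xi(y)\in U_{\kappa(y)}$ for all closed $y$. So $\xi$ has a value $\xi(x)\in\Qbar$ at every point $x$, and $\xi(x_H)=\xi(H)$.

\begin{lemma}\label{lem:two}
If $\dim R=2$, then every unit class is the class of an element of $1+\mm$.
\end{lemma}

\begin{proof}
Here $R[1/p]$ is a Dedekind domain and $Y$ is its spectrum. By Lemma~\ref{lem:unram}, a unit class $\xi$ has order zero at each closed point. The group $K^\times/R[1/p]^\times$ is free, and by Fact~\ref{fact:class} it has finite index in the group of divisors on $Y$. So its $p$-adic completion injects into that of the group of divisors. It follows that $\xi\in\Kum(R[1/p])$.

Write $R[1/p]^\times=R^\times\times\Gamma$, where $\Gamma$ is free of finite rank. Then
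\[
\Kum(R[1/p])=(1+\mm)\times(\Gamma\otimes\Zz_p).
\]
By Lemma~\ref{lem:max}, each nontrivial element of $\Gamma$ has a value which is not a unit. So there are finitely many closed points $y_1,\ldots,y_n$ such that $f\mapsto(\val f(y_i))_i$ embeds $\Gamma$ into $\Zz^n$. This map remains injective after tensoring with $\Zz_p$. Hence $\xi$ has trivial component in $\Gamma\otimes\Zz_p$.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $\xi$ be a unit class. Let $\qq$ be a prime of $R$ such that $p\notin\qq$, $R_\qq$ is regular, and $\dim R/\qq=2$. Let $B$ be the normalization of $R/\qq$. Then $\Spec B[1/p]$ maps canonically to $Y$, and there is $u_\qq\in B$ such that $\xi(x)=z(u_\qq)$ whenever the point $x$ is induced by an $\cO_k$-algebra homomorphism $z\colon B\to\Zbar$.
\end{lemma}

\begin{proof}
We may regard $\qq$ as a point $y$ of $Y$, with $\kappa(y)=\Frac(B)$. The morphism exists because $B[1/p]$ is Dedekind and $Y$ is proper over $R[1/p]$. Lemma~\ref{lem:lift}, applied to $\cO_{Y,y}$ and to each $p$-adically closed algebraic extension of $\kappa(y)$, shows that $\xi(y)$ is a unit class for the $p$-adic domain $B$. By Lemma~\ref{lem:two} it is the class of a principal unit $u_\qq$ of $B$.

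Let $z$ have kernel $\pp$, and let $x$ be supported at $y_0$. The local homomorphism $\cO_{Y,y_0}\to B_\pp$ sends $\xi$ to an element of $\Kum(B_\pp)$ whose image in $\Kum(\kappa(y))$ is $u_\qq$. As $\Kum(B_\pp)\to\Kum(\kappa(y))$ is injective, this element is $u_\qq$. Now reduce modulo $\pp$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:units}]
Uniqueness follows from Lemma~\ref{lem:max}. Choose a basis $u_1,\ldots,u_n$ of $K$ over $\Frac\Lambda$ consisting of elements of $1+\mm$. Choose a nonzero $\delta\in p\Lambda$ such that $R[1/\delta]$ is \'etale over $\Lambda[1/\delta]$ and free with this basis. Above each $t\in D$ with $\delta(t)\ne0$ there are exactly $n$ points. Put
\[
\tau_i(t)=\sum_{x\text{ above }t}u_i(x)\,\xi(x).
\]

We check that $\tau_i$ satisfies the hypothesis of Lemma~\ref{lem:hartogs}. A coordinate line over $F$ is given by a finite homomorphism $\Lambda\to A=\cO_F[[S]]$. Suppose that it does not kill $\delta$. Then $R\otimes_\Lambda\Frac(A)$ is a product of finite extensions $E_j$ of $\Frac(A)$. The kernel $\qq_j$ of $R\to E_j$ satisfies the hypotheses of Lemma~\ref{lem:curve}, and $u_{\qq_j}\in E_j$ is integral over $A$. Away from the zeros of $\delta$, the restriction of $\tau_i$ to the line is given by
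\[
\sum_j\Tr_{E_j/\Frac(A)}(u_iu_{\qq_j})\in A.
\]
So each $\tau_i$ is given by an element of $\Lambda$.

The trace form of $R[1/\delta]$ over $\Lambda[1/\delta]$ is perfect. Hence there is $u\in R[1/\delta]$ with $\Tr(u_iu)=\tau_i$ for all $i$. Above each $t$ with $\delta(t)\neq 0$ the matrix $(u_i(x))_{i,x}$ is invertible. Therefore $u(x)=\xi(x)$ whenever $\delta(x)\neq0$. These values are principal units, so $u\in R$ by Lemma~\ref{lem:max}, and then $u\in1+\mm$.

Finally let $x$ be an arbitrary point. Choose an integral curve in $Y$ through its support on which $\delta$ is not identically zero. The generic point of this curve is a prime $\qq$ as in Lemma~\ref{lem:curve}, and $\Spec B[1/p]$ maps onto the curve. The element $\delta(u-u_\qq)$ of $B$ is killed by every $\cO_k$-algebra homomorphism to $\Zbar$. So $u=u_\qq$ in $B$, and $u(x)=\xi(x)$.
\end{proof}

\section{Isomorphisms of Galois groups}\label{sec:proof}
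\noindent
Let $\varphi\colon G\to G'=G_{K'}$ be as in Theorem~\ref{thm:main}, with $R$ and $R'$ normal. The group $G$ has $p$-adic subgroups, hence so does $G'$. By Fact~\ref{fact:kep} and Lemma~\ref{lem:dominate}, $R'$ is a $p$-adic domain. As $R$ has infinitely many primes of height one, $K$ has infinitely many quadratic extensions. So $K'$ is not a $p$-adic field, and $\dim R'\ge2$. The situation is now symmetric. We mark the objects attached to $K'$ with a prime.

By Corollary~\ref{cor:delta} we have $\varphi(\Delta)=\Delta'$. So $\varphi$ induces an isomorphism
\[
\alpha\colon G_k\to G_{k'}.
\]
By Fact~\ref{fact:local}(1) we can choose an $\alpha$-equivariant isomorphism $\iota\colon\Zz_p(1)\to\Zz_p(1)'$.

If $F/k$ and $F'/k'$ are finite extensions which correspond under $\alpha$, then $\alpha$ and $\iota$ induce an isomorphism $\Kum(F)\to\Kum(F')$. It maps $U_F$ onto $U_{F'}$, by Section~\ref{sec:kummer} and Fact~\ref{fact:local}(1). These maps are compatible as $F$ grows. They define an $\alpha$-equivariant group isomorphism
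\[
\theta\colon U\to U'
\]
between the groups of principal units of $\Qbar$ and $\Qbar'$.

\begin{lemma}\label{lem:transport}
Let $L/K$ and $L'/K'$ be finite extensions with $\varphi(G_L)=G_{L'}$. There is a unique bijection $u\mapsto u'$ from $1+\mm_L$ to $1+\mm_{L'}$ such that
\[
u'(\varphi(H))=\theta(u(H))
\]
for all $p$-adic subgroups $H\le G_L$.
\end{lemma}

\begin{proof}
The maps $\varphi$ and $\iota$ induce an isomorphism $\Kum(L)\to\Kum(L')$ which commutes with restriction to corresponding subgroups. It sends the class of $u$ to a class whose value at $\varphi(H)$ is $\theta(u(H))$. Every $p$-adic subgroup of $G_{L'}$ has the form $\varphi(H)$, so this is a unit class. Proposition~\ref{prop:units} gives $u'$. The same construction for $\varphi^{-1}$ gives the inverse map.
\end{proof}

\noindent
So far $\theta$ is only known to be continuous on each $U_F$ separately, as it would be for any isomorphism $\alpha$. The next lemma gives continuity on their union.

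\begin{lemma}\label{lem:cont}
$\theta$ is a homeomorphism for the $p$-adic topologies on $U$ and $U'$.
\end{lemma}

\begin{proof}
Fix $n\ge1$ and let $W=1+p^n\Zbar$. All values of $u=1+p^nT_1$ lie in $W$. By Lemma~\ref{lem:transport} and Corollary~\ref{cor:points}, $\theta$ maps the set of values of $u$ onto the set of values of $u'$. In particular $u'$ takes infinitely many values, so $u'\notin k'$. By Lemma~\ref{lem:open}, the subgroup $\theta(W)$ contains a nonempty open set, and is therefore open. So $\theta^{-1}$ is continuous. By symmetry, so is $\theta$.
\end{proof}

\begin{proposition}\label{prop:geom}
$\alpha$ is induced by a field isomorphism $\sigma_0\colon\Qbar\to\Qbar'$.
\end{proposition}

\begin{proof}
The logarithm $U\to\Qbar$ is a surjective local homeomorphism whose kernel is the torsion subgroup of $U$. So $\theta$ induces an additive $\alpha$-equivariant homeomorphism $\Qbar\to\Qbar'$. It is $\Qq_p$-linear by continuity, and it extends to an $\alpha$-equivariant $\Qq_p$-linear isomorphism $\Cc_p\to\Cc_p'$ of the completions.

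Let $V$ be a $p$-adic representation of $G_{k'}$. As $\alpha$ preserves the cyclotomic character, for each $i\in\Zz$ we obtain an isomorphism of $\Qq_p$-vector spaces
\[
(\alpha^*V\otimes_{\Qq_p}\Cc_p(i))^{G_k}\cong(V\otimes_{\Qq_p}\Cc_p'(i))^{G_{k'}}.
\]
Taking $V=\Qq_p$ and $i=0$ gives $[k:\Qq_p]=[k':\Qq_p]$. Summing dimensions over $i$ now shows that $\alpha^*V$ is Hodge--Tate whenever $V$ is. Apply Fact~\ref{fact:local}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The choice of $\iota$ was arbitrary. We now take the one induced by $\sigma_0$, so that $\theta$ is the restriction of $\sigma_0$. For $L$ and $L'$ as in Lemma~\ref{lem:transport}, define a bijection $\sigma_L\colon\mm_L\to\mm_{L'}$ by $\sigma_L(f)=(1+f)'-1$. Then
\begin{equation}\label{eq:sigma}
\sigma_L(f)(\varphi(H))=\sigma_0(f(H))
\end{equation}
for all $p$-adic subgroups $H\le G_L$. Elements of $R_{L'}$ are determined by their values, and $\sigma_0$ is a field isomorphism. Hence $\sigma_L$ is additive and multiplicative. Every element of $L$ is a quotient of elements of $\mm_L$, and likewise for $L'$, so $\sigma_L$ extends to a field isomorphism $L\to L'$.

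By \eqref{eq:sigma} these isomorphisms are compatible as $L$ grows. Let $\sigma\colon\Kbar\to\overline{K'}$ be their union. Suppose that $L/K$ is Galois, $f\in\mm_L$, and $g\in G$. By \eqref{eq:conj} and \eqref{eq:sigma}, the values of $\sigma(gf)$ and $\varphi(g)\sigma(f)$ at $\varphi(gHg^{-1})$ are
\[
\sigma_0(g(f(H)))\quad\text{and}\quad\varphi(g)(\sigma_0(f(H))).
\]
These agree, since $\sigma_0$ induces $\alpha$. So $\sigma g=\varphi(g)\sigma$. We have $\sigma(K)=K'$, and \eqref{eq:R} shows that $\sigma(R)=R'$.

For uniqueness, let $\rho$ be an automorphism of $\Kbar$ which commutes with $G$. It preserves each finite extension $L$ of $K$, each $M_H$, and each valuation ring of $w_H$. By \eqref{eq:R} it preserves each $R_L$. An automorphism of $R$ is $\mm$-adically continuous, so $\rho$ fixes $\Zz_p$ pointwise. Thus $\rho$ acts on $\Qbar$ as an element of $G_{\Qq_p}$ which centralizes $G_k$. For every finite $F/k$ it then acts trivially on $G_F^{\mathrm{ab}}$, hence on $F^\times$ by local class field theory. So $\rho$ fixes $\Qbar$ pointwise. For $f\in R_L$ and every $p$-adic subgroup $H\le G_L$ we get $(\rho f)(H)=\rho(f(H))=f(H)$. Hence $\rho f=f$, and $\rho$ is the identity.
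\end{proof}

\section{The first-order theory}
\noindent
We now drop the standing assumptions on $R$, and allow any characteristic. The first result combines Fact~\ref{fact:dwy} with Julia Robinson's formula for $\Zz_p$ in $\Qq_p$.

\begin{proposition}\label{prop:def}
Let $R$ be a normal quasi-excellent henselian local domain with fraction field $K$. Then $R$ is existentially definable in $K$, with parameters.
\end{proposition}

\begin{proof}
We may suppose that $R\neq K$. By Fact~\ref{fact:dwy} there are an \'etale image $W\subseteq K$ and a nonzero $a\in R$ with $aR\subseteq W\subseteq R$. The set $W$ is existentially definable. Let $\pp_1,\ldots,\pp_n$ be the height one primes containing $a$. Choose $\varpi_i\in\pp_i$ with $\ord_{\pp_i}\varpi_i=1$, and a prime number $\ell$ which is invertible in $R$. We claim that
\[
R=\{f\in K: af\in W,\text{ and }1+\varpi_if^\ell\text{ is an $\ell$th power for each }i\}.
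\]
Hensel's lemma shows that $R$ is contained in the right hand side. Let $f$ belong to the right hand side. As $af\in R$, we have $\ord_\pp f\ge0$ for all height one primes $\pp$ other than the $\pp_i$. If $\ord_{\pp_i}f<0$, then $1+\varpi_if^\ell$ has order $1+\ell\ord_{\pp_i}f$ at $\pp_i$, so it is not an $\ell$th power. Thus $f$ has no poles, and $f\in R$ by normality.
\end{proof}

\begin{corollary}\label{cor:ee}
Let $R$ and $R'$ be complete Noetherian normal local domains with finite residue fields. If their fraction fields $K$ and $K'$ are elementarily equivalent, then $R\cong R'$.
\end{corollary}

\begin{proof}
Let $q$ bound the sizes of both residue fields, and let $\ell$ be a prime number invertible in both rings. Call a local ring $(A,\mathfrak n)$ \emph{admissible} if $|A/\mathfrak n|\le q$ and the group $1+\mathfrak n$ is $\ell$-divisible. This is a first-order condition, and $R$ and $R'$ satisfy it.

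Every admissible subring $A$ of $K$ lies in $R$. Indeed, each discrete valuation on $K$ vanishes on $1+\mathfrak n$, so $\mathfrak n\subseteq R$, and $A$ is integral over the subring generated by $\mathfrak n$. The same holds in $K'$.

By Proposition~\ref{prop:def} there is one formula $\psi(x;\bar y)$ such that $R$ and $R'$ are both defined by instances of $\psi$. The union of all instances which are admissible subrings is $R$ in $K$ and $R'$ in $K'$. So the two rings are defined by the same formula without parameters, and they are elementarily equivalent. As the maximal ideals are finitely generated, it follows that the finite rings $R/\mm^n$ and $R'/\mm'^n$ are isomorphic for every $n$. The sets of such isomorphisms form an inverse system of nonempty finite sets, and any element of its limit is an isomorphism $R\to R'$.
\end{proof}

\end{document}
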